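\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Cs}{\mathsf C}
\newcommand{\Rs}{\mathsf R}
\newcommand{\Ms}{\mathsf M}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Sc}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Fk}{\mathrm{F}}
\newcommand{\nin}{n_{\mathrm{in}}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title{Long time justification of discrete wave turbulence: Full lifespan of the direct interaction equations}
\author{Claude}
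\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic Schr\"odinger equation with Gaussian data on a large square torus in dimension $d\geq3$, at the scaling laws for which exact resonances dominate and the wave kinetic equation fails. We prove that the two-time spectrum converges to the solution of Kraichnan's direct interaction equations on \emph{every} time interval on which that solution exists. Neither the time nor the profile of the data is assumed small.

The proof does not sum the Duhamel series. We build a Wick ordered approximate solution whose Lipschitz constant, as a function of the data, is controlled by its variance. Its error is a sum of Feynman diagrams. Adapting the cutting analysis of Deng and Hani, we show that only two structures prevent these diagrams from being small, and we remove each by a stability argument.
\end{abstract}
\tableofcontents

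\section{Introduction}
\subsection{Setup and the main result}
On a square torus, kinetic theory describes weakly nonlinear waves only as long as the nonlinearity is not too weak. Beyond that point the exact resonances take over, and one speaks of \emph{discrete wave turbulence} \cite{Naz}. We determine the statistics of this regime, for times that are not small on its natural scale.

Let $d\geq 3$. On $(\Rb/2\pi L\Zb)^d$ consider
\begin{equation}\label{nls}\tag{NLS}
i\partial_tu+\Delta u=\alpha|u|^2u,\qquad u(t,x)=L^{-d/2}\sum_{k\in\Zb^d}\widehat u(t,k)e^{ik\cdot x/L},
\end{equation}
with data $\widehat u(0,k)=\sqrt{\nin(k/L)}\,g_k$. The $g_k$ are independent standard complex Gaussians. The profile $\nin\geq0$ is continuous and decays faster than any power. We take $\alpha=L^{-\gamma}$ with $\gamma>1$, and define the \emph{resonant time} $T_{\mathrm{res}}=L/\alpha$. With $M=L^{-d}\sum_k|\widehat u(0,k)|^2$, set
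\begin{equation}\label{defa}
a_k(t)=\exp\big(i(L^{-2}|k|^2+2\alpha M)T_{\mathrm{res}}t\big)\,\widehat u(T_{\mathrm{res}}t,k).
\end{equation}

\subsubsection{The direct interaction equations}
The unknowns are a covariance $\Cs(t,s,\xi)$ and a response function $\Rs(t,s,\xi)$, the latter defined for $t\geq s$. Both are real. Let
\[\dd\nu=\frac{\zeta(d-1)}{\zeta(d)}\,\delta(x\cdot y)\dd x\dd y,\qquad \xi_1=\xi+x,\quad\xi_2=\xi+x+y,\quad\xi_3=\xi+y.\]
Writing $\Cs_j=\Cs(t,s,\xi_j)$ and $\Rs_j=\Rs(t,s,\xi_j)$, define
\begin{equation}\label{GS}
\Gamma(t,s,\xi)=2\int\Cs_1\Cs_2\Cs_3\dd\nu,\qquad \Sigma(t,s,\xi)=\int\big(2\Cs_1\Rs_2\Cs_3-4\Rs_1\Cs_2\Cs_3\big)\dd\nu.
\end{equation}
The equations are
\begin{equation}\label{dia}\tag{DIA}
\left\{\begin{aligned}
&\partial_t\Rs(t,s)=\int_s^t\Sigma(t,r)\Rs(r,s)\dd r,\qquad\Rs(s,s)=1,\\
&\Cs(t,s)=\Rs(t,0)\Rs(s,0)\nin+\int_0^t\!\!\int_0^s\Rs(t,t')\Gamma(t',s')\Rs(s,s')\dd s'\dd t'.
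\end{aligned}\right.
\end{equation}
A solution on $[0,\tau]$ is a continuous pair for which $\langle\xi\rangle^{3d}\Cs$ and $\Rs$ are bounded. Solutions exist locally and are unique (Appendix \ref{appcount}). Let $\tau_{\max}\in(0,\infty]$ be the lifespan.

\subsubsection{The main result}
\begin{thm}\label{main}
Let $d\geq3$ and $\gamma>1$, and let $\tau$ be any number with $0<\tau<\tau_{\max}$. For large $L$, with probability at least $1-e^{-(\log L)^2}$, equation \eqref{nls} has a smooth solution on $[0,\tau T_{\mathrm{res}}]$. Put $a=0$ when it does not. Then
\begin{equation}\label{lim1}
\lim_{L\to\infty}\ \sup_{t,s\in[0,\tau]}\ L^{-d}\sum_{k\in\Zb^d}\Big|\Eb\, a_k(t)\overline{a_k(s)}-\Cs(t,s,k/L)\Big|=0.
\end{equation}
Moreover, for every bounded continuous $\varphi$,
\begin{equation}\label{lim2}
\lim_{L\to\infty}\ \sup_{t,s\in[0,\tau]}\Eb\,\bigg|L^{-d}\sum_k\varphi(k/L)a_k(t)\overline{a_k(s)}-\int\varphi(\xi)\Cs(t,s,\xi)\dd\xi\bigg|=0.
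\end{equation}
\end{thm}
We add some remarks.
\begin{itemize}
\item At $t=s$ the phases in \eqref{defa} drop out, so $\Cs(t,t,\cdot)$ is the limit of the spectrum $|\widehat u|^2$. By \eqref{lim2} this holds for a typical solution and not only on average.
\item The proof uses only $|\alpha|L\log L\to0$, and the sign of $\alpha$ plays no role.
\item The spectrum does move. Expanding \eqref{dia}, with $n=\nin(\xi)$ and $n_j=\nin(\xi_j)$, gives
\[\Cs(t,t)=n+2t^2\int(n_1n_2n_3+nn_1n_3-nn_2n_3-nn_1n_2)\dd\nu+O(t^3).\]
Suppose $\nin\not\equiv0$ has compact support. Take a ball of almost maximal radius in $\{\nin>0\}$. The concentric ball that is $\sqrt2$ times larger contains a zero $\xi$ of $\nin$. This $\xi$ completes a rectangle with three corners in the smaller ball, so the integral is positive at $\xi$.
\end{itemize}

\subsection{Background and literature}
Deng and Hani derived the wave kinetic equation for short kinetic times in \cite{DH21,DH23}, and on its whole lifespan in \cite{DHlong}. On the square torus these results cover $0<\gamma<1$, and \cite{DH23} explains why that equation cannot hold for larger $\gamma$.

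Less is known when exact resonances dominate. For smooth deterministic profiles the limit is the continuous resonant equation \cite{FGH,BGHS}. For random data, Deng, Nahmod and Yue \cite{DNY} proved that the solution stays close to a linear one up to time $L^{-\epsilon}T_{\mathrm{res}}$. They left open whether any effective equation holds at time $T_{\mathrm{res}}$. Dymov, Kuksin, Maiocchi and Vl\u{a}du\c{t} \cite{DKMV} treated a damped and driven equation with $\alpha\to0$ taken first, and found the limit of the second order truncation of the solution. Zahedi \cite{Zah} obtained a resonant limit for a coupled quintic system, for short times of order $1/\alpha$.

Systems of the form \eqref{dia} were introduced as closures for turbulence by Kraichnan \cite{Kra59}; see also Wyld \cite{Wyld}. They are the formal limit of models with random couplings \cite{Kra61,HR}, and Dartois, Evnin, Lionni, Rivasseau and Valette \cite{DELRV} studied the corresponding leading diagrams for random resonant systems. In Theorem \ref{main} the couplings are not random. We know of no earlier derivation of such a closure from a deterministic PDE that is valid on the whole lifespan of the limit.

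\subsection{The scaling laws}
The function $\alpha^{1/2}Lu(L^2t,Lx)$ solves the cubic equation with coupling $1$ on the unit torus. Its data have frequency $L$ and size $1$ in $H^s$, where $\gamma=2+2s$. Thus $\gamma>1$ is the probabilistically subcritical range $s>-1/2$ of \cite{DNY}, and $T_{\mathrm{res}}$ becomes $L^{1+2s}$. Theorem \ref{main} therefore answers the question of \cite{DNY} for the cubic equation in $d\geq3$. By the last remark above, it also shows that their exponent $1+2s$ is sharp.

\subsection{Ingredients of the proof}
The central idea comes from \cite{DH23}. One views a Feynman diagram as a four-valent graph, called a \emph{molecule}, and separates the atoms of \emph{small gap} from those of \emph{large gap}. Cutting then confines all failures of the counting estimates to a short list of structures, called \emph{vines}. Here the size of a gap is arithmetic: it is the length of the primitive vector in its direction. Two structures survive, which correspond to vines (I) and (II) of \cite{DH23}. They are of critical size rather than divergent, so we do not need the twist cancellation of that paper. However, they must be controlled for long times.

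We use several other known ideas. The norms of flattenings of a tensor, and the reduction to polynomially many tensors in Section \ref{secnorm}, are used as in \cite{DNY}; see \cite{BLNV} for general matrix chaos inequalities. The Gaussian comparison is the Maurey--Pisier inequality \cite{Pis}. The relation between Wick ordered trees and a memory term parallels the Onsager correction in message passing \cite{BLM}. Splitting a Wick product into creation and annihilation words follows the proofs of Haagerup type inequalities \cite{Boz}.

\subsection{What is left open}
We do not treat $d=2$ or $\gamma=1$. The convergence in \eqref{lim1} is averaged in $k$. We do not decide whether $\tau_{\max}$ can be finite.

\section{Preparations}
\subsection{Preliminary reductions}
Put $Z=L^{d-1}$ and $\mu=2/(\alpha L)$, so that $\mu/\log L\to\infty$. Since $|k+x|^2-|k+x+y|^2+|k+y|^2-|k|^2=-2x\cdot y$, equation \eqref{nls} is equivalent to
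\begin{equation}\label{eqa}
\partial_ta=-i\sum_{\omega\in\Zb}e^{i\mu\omega t}J^\omega(a,a,a)-iJ^*(a,a,a),\qquad a(0)=a_{\mathrm{in}}:=\sqrt{\nin(k/L)}\,g_k.
\end{equation}
Here $J^*(f_1,f_2,f_3)_k=-Z^{-1}f_{1,k}\overline{f_{2,k}}f_{3,k}$ and
\[J^\omega(f_1,f_2,f_3)_k=Z^{-1}\sum_{x\cdot y=\omega,\ x,y\neq0}f_{1,k+x}\overline{f_{2,k+x+y}}f_{3,k+y}.\]
We call $(k,k_1,k_2,k_3)=(k,k+x,k+x+y,k+y)$ a \emph{quadruple} of $J^\omega$, and $x,y$ its \emph{gaps}.

\subsection{Parameters, notations and norms}\label{secnot}
Fix $\tau<\tau_{\max}$. Let
\[\theta=L^{-1/(10d)},\qquad\varepsilon=L^{-1/10},\qquad N=\lfloor(\log L)^2\rfloor,\qquad q=2\lfloor(\log L)^6\rfloor.\]
A small parameter $h>0$ is fixed before $L\to\infty$. Constants $C$ may depend on $d,\tau,\nin,\Cs,\Rs$, but not on $h$ or $L$. The symbols $C_h$ and $o(1)$ may depend on $h$.

We partition $\Zb^d$ into cubes $Q$ of side $\lfloor L\rfloor$. If three entries of a quadruple lie in given cubes, the fourth lies in one of $C$ cubes. A function of $\xi$ acts on sequences as a multiplier, with $\xi=k/L$.

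A gap $r\neq0$ is \emph{small} if $|r|/\gcd(r)\leq\theta^{-1}$, and \emph{large} otherwise. Write $J^0=J^{\LG}+J^{\SG}$, where $J^{\LG}$ contains the quadruples with two large gaps.

\begin{lem}\label{count}
Consider the quadruples of $J^\omega$ in four given cubes. Uniformly in $\omega$ and the cubes:
\begin{enumerate}[(1)]
\item At most $CZ^2$ have one given entry, and at most $CZ$ have two given entries.
\item At most $C\theta Z$ have two large gaps and two given entries.
\item At most $CL^{-9/10}Z^2$ have a small gap and one given entry.
\end{enumerate}
Also, $Z^{-2}\sum F(x/L,y/L)\to\int F\dd\nu$, where the sum is over large gaps with $x\cdot y=0$. The convergence is uniform on compact families of continuous functions with a common compact support.
\end{lem}
The proof is in Appendix \ref{appcount}. If the indices of a tensor $T$ are split into two sets $I$ and $O$, then $\|T\|_{I\to O}$ is the norm of the corresponding operator between $\ell^2$ spaces. This operator is called a \emph{flattening} of $T$.

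For a random vector or matrix, $\|\cdot\|_p$ is the $L^p$ norm of its $\ell^2$ or operator norm. All random matrices below are estimated in blocks of size $L^{O(1)}$. A polynomial $F=(F_k)$ in $(g_j,\overline{g_j})_{|j|\leq L^2}$ is \emph{covariant} if substituting $e^{i(\phi+j\cdot z)}g_j$ for $g_j$ multiplies $F_k$ by $e^{i(\phi+k\cdot z)}$. With $DF$ the real Jacobian in $g$, set
\[|F|_{\Lip}=\sum_Q\|\one_QDF\|_q.\]

We use the Fock representation \cite{Jan}, in which each Gaussian is a creation operator plus an annihilation operator and Wick products are normal ordered. Let $\|\cdot\|_{\Fk}$ be the norm of an operator on $\ell^2\otimes L^2$, restricted to chaos degree at most $q^2$. We need two facts.
\begin{enumerate}[(F1)]
\item If $Y$ is a matrix of polynomials of bounded degree, then $\|Y\|_q\leq2\|Y\|_{\Fk}$. Indeed, $\Eb\operatorname{tr}(Y^*Y)^{q/2}=\sum_l\langle e_l\otimes1,(Y^*Y)^{q/2}e_l\otimes1\rangle$, and the dimension costs a factor $L^{O(1)/q}$.
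\item A normal ordered operator of bounded degree with kernel $T$ has $\|\cdot\|_{\Fk}\leq L^{o(1)}\|T\|_{I\to O}$. Here $I$ consists of the input index and the annihilated indices, and $O$ of the output index and the created indices. The reason is that each creation or annihilation costs $O(q)$.
\end{enumerate}
All our bounds for $\|\cdot\|_{\Fk}$ also hold with $2q^2$ in place of $q^2$. They can therefore be multiplied along products of bounded length.

\subsection{The ansatz and the main estimates}
Let $0\leq\chi\leq1$ be a continuous cutoff equal to $1$ on the unit ball, and let $n_h(\xi)=\chi(h\xi)^2\nin(\xi)$. Using the solution of \eqref{dia}, define
\begin{equation}\label{ansatz}
\begin{gathered}
A(t)=\Rs(t,0)\sqrt{n_h}\,g+\int_0^t\Rs(t,s)\eta(s)\dd s,\\
\eta(s)=-i\,\one_{s\geq h}:\!J^{\LG}(A,A,A)(s-h)\!:.
\end{gathered}
\end{equation}
The colons mean that the three factors are multiplied by the Wick product. Because of the delay $h$, this recursion ends after $\tau/h$ steps. Hence $A(t)$ is a covariant polynomial of degree at most $C_h$, supported in $|k|\leq C_hL$. It is a finite sum, over ternary trees, of time integrals of Wick ordered terms. The first equation in \eqref{dia} gives
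\begin{equation}\label{eqA}
\partial_tA(t)=\eta(t)+\int_0^t\Sigma(t,s)A(s)\dd s.
\end{equation}
Define $\Cs^h$ by the second equation in \eqref{dia}, with the same $\Rs$, with $n_h$ in place of $\nin$, and with $\one_{t',s'\geq h}\Gamma[\Cs^h](t'-h,s'-h)$ in place of $\Gamma(t',s')$. Define $\Sigma^h(t,s)$ by \eqref{GS} with $\Cs^h(t,s-h)$ in place of $\Cs(t,s)$. Integrals $\int_h^t$ are zero for $t<h$.

The following estimates hold for small $h$, uniformly for times in $[0,\tau]$.

\begin{prop}\label{pcov}
We have $\langle\xi\rangle^{3d}|\Cs^h-\Cs|\leq Ch$. Uniformly in $k$,
\[\Eb A_k(t)\overline{A_k(s)}=\Cs^h(t,s,k/L)+o(1).\]
\end{prop}

\begin{prop}\label{plip}
We have $|A(t)|_{\Lip}+|\partial_tA(t)|_{\Lip}\leq C+o(1)$, with $C$ independent of $h$.
\end{prop}

\begin{prop}\label{pres}
There are covariant polynomials $E_1,E_2$, supported in $C_h$ cubes, such that
\[-iJ^{\LG}(A,A,A)(t)=\eta(t+h)+\int_h^t\Sigma^h(t,s)A(s-h)\dd s+E_1(t)+E_2(t),\]
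with $|E_1|_{\Lip}=o(1)$ and $\|E_2\|_q\leq L^{1/2-1/(30d)}$.
\end{prop}

\begin{prop}\label{pnorm}
For $n\leq(\log L)^3$ there are finite dimensional normed spaces $(\Xc_n,|\cdot|)$ of polynomial vectors, increasing in $n$ with contractive inclusions, that have the following properties. Let $p=(\log L)^2$.
\begin{enumerate}[(a)]
\item A covariant $F$ of degree at most $n$ lies in $\Xc_n$, and $|F|\leq|F|_{\Lip}$.
\item $J^\omega$ maps $\Xc_{n_1}\times\Xc_{n_2}\times\Xc_{n_3}$ to $\Xc_{n_1+n_2+n_3}$ with norm at most $C$. For $J^*$ the norm is $o(1)$.
\item $|J^{\SG}(A,A,A)(t)|=o(1)$ in $\Xc_n$, for $n\geq4\deg A$.
\item For any position of the free slot, with $\omega$ ranging over $\Zb\cup\{*\}$,
\[\Big\|\sum_{Q_1,Q_2}\sup_{\omega,Q_3,Q_0}\big\|\one_{Q_0}J^\omega(\one_{Q_1}F,\one_{Q_2}F',\one_{Q_3}\cdot)\big\|\Big\|_p\leq C|F||F'|.\]
\item We have $\sum_Q\|\one_QF\|_2\leq CL^{d/2}|F|$, and
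\[\sum_Q\Big\|\sup_{t,z}\Big|\sum_{k\in Q}F_ke^{i(k\cdot z-|k|^2t)}\Big|\Big\|_p\leq L^{d/2+o(1)}|F|.\]
\end{enumerate}
\end{prop}

\section{Overview of the proof}
\subsection{The main difficulty}
A stability argument on $[0,\tau]$ needs a bound for the operator $J^\omega(a,a,\cdot)$ that does not grow with $L$. Gaussian comparison bounds this operator by $K^2$, where $K$ is the Lipschitz constant of the map $g\mapsto a$. Applied to the true solution this gives $K'\lesssim K^3$, which is useful only for short times. We therefore need an approximate solution whose Lipschitz constant is controlled by its variance, since the variance is controlled by \eqref{dia}. The Wick ordered ansatz has this property. The price is that one must compare the Wick product with the ordinary product.

\subsection{The two vines}
The difference between the two products is a sum of molecules. Those that reduce to trees produce the memory term in \eqref{eqA}. The others have small Lipschitz constant, with two exceptions.

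The first is a \emph{closed rung} that disconnects the molecule. Its contribution is $E_2$. This term is so small in $\ell^2$ that Strichartz estimates can absorb it.

The second is an atom of small gap. Its contribution is too large for that. We cut the atom, which writes it as a small random operator acting on $A$. The norm of Proposition \ref{pnorm} is designed to treat this operator as if it were independent of $g$.

\subsection{Plan of the paper}
Section \ref{secmol} proves a rigidity theorem for molecules. Section \ref{secans} deduces Propositions \ref{pcov}--\ref{pres} from it. Section \ref{secnorm} proves Proposition \ref{pnorm}, and Section \ref{secend} proves Theorem \ref{main}. The appendix contains the counting estimates and a random matrix bound.

\section{Molecules and the rigidity theorem}\label{secmol}
\begin{df}
A \emph{molecule} $G$ is a finite connected directed multigraph whose vertices, called \emph{atoms}, have two incoming and two outgoing edges. An edge is either a \emph{bond} between atoms or a \emph{leg} with a free end.

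A \emph{decoration} assigns to each edge $e$ a momentum $k_e\in\Zb^d$ with $|k_e|\leq C_hL$. At each atom the four momenta must form a quadruple of $J^{\LG}$, with $k_1,k_3$ incoming and $k,k_2$ outgoing. If $G$ has $n$ atoms, its tensor $T_G$ is $Z^{-n}$ times the number of decorations with given momenta on the legs.
\end{df}
Momentum and the sum of the squares are conserved at each atom. The four momenta at an atom are distinct, since they are the corners of a nondegenerate rectangle.

\begin{df}
A \emph{rung} is a pair of atoms $v_1,v_2$ joined by exactly two bonds, together with a labeling $e,f$ of the other edges at $v_1$ and $e',f'$ of the other edges at $v_2$. A decoration \emph{closes} the rung if one of $e,e'$ enters the pair, the other leaves it, and $k_e=k_{e'}$. In that case also $k_f=k_{f'}$.

Suppose the legs are split into nonempty sets $I$ and $O$. Delete $v_1$ and $v_2$, and regard a leg attached to them as a component by itself. The rung \emph{divides} $I$ from $O$ if each of $e,e'$ then lies in a component that has legs in $I$ and none in $O$, and each of $f,f'$ in a component that has legs in $O$ and none in $I$.
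\end{df}
Each component has an even number of free ends. So if a dividing rung exists, then $|I|$ and $|O|$ are even.

\begin{thm}\label{rigid}
Let $G$ be a molecule with at least one atom, with legs split into nonempty sets $I$ and $O$. Constants may depend on $G$ and $h$.
\begin{enumerate}[(1)]
\item We have $\|T_G\|_{I\to O}\lesssim1$.
\item Suppose that $G$ has no triple bond, and that $G$ is not a tree in which one edge separates $I$ from $O$. Then the part of $T_G$ coming from decorations that close no dividing rung has norm $\lesssim\theta^{1/2}$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Step 1: ordering the atoms.} We may assume that a decoration exists, so there is no loop. Attach the legs in $I$ to a new vertex $s$ and the legs in $O$ to a new vertex $t$, and join $s$ to $t$. This graph has no cut vertex. Indeed, suppose a set of atoms without legs met the rest at a single atom. It would do so through one incoming and one outgoing bond, and these would carry equal momenta.

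By the theorem of Lempel, Even and Cederbaum \cite{LEC}, the vertices can be ordered from $s$ to $t$ so that every atom has an earlier and a later neighbor. Let $m(v)\in\{1,2,3\}$ be the number of edges from $v$ to later vertices.

Let $N_I$ be the largest number of decorations with given momenta on $I$, and define $N_O$ in the same way. Choose the momenta atom by atom, in increasing order for $N_I$ and in decreasing order for $N_O$. Lemma \ref{count}(1) gives
\[N_I\lesssim\prod_vZ^{m(v)-1},\qquad N_O\lesssim\prod_vZ^{3-m(v)}.\]
Schur's test gives $\|T_G\|_{I\to O}\leq Z^{-n}(N_IN_O)^{1/2}$, which proves (1). For (2) it suffices to split the decorations into boundedly many classes, and to gain a factor $\theta$ in $N_I$ or $N_O$ for each class.

\emph{Step 2: finding a rung.} If some $m(v)=2$, then Lemma \ref{count}(2) gives the gain. Otherwise call $v$ \emph{splitting} if $m(v)=3$ and \emph{merging} if $m(v)=1$.

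Suppose no bond joins a splitting atom to a later merging atom. Then the atoms of each kind form a forest, and each tree of these forests meets the rest of $G$ only through its root edge. As $G$ is connected, it is a tree with an edge separating $I$ from $O$. This case was excluded.

So there are such bonds. Choose one, from $v_1$ to $v_2$, whose endpoints are closest in the order. Any other increasing path from $v_1$ to $v_2$ through further atoms would contain a closer pair. Hence we can reorder, without changing any $m(v)$, so that $v_1$ and $v_2$ are consecutive. If they are joined by a single bond, then exchanging them gives $m(v_1)=m(v_2)=2$, and we gain. Otherwise they form a rung, with earlier edges $e,e'$ and later edges $f,f'$.

\emph{Step 3: cutting the rung.} Fix $k_e$ and $k_{e'}$. If the rung is not closed, the two conservation laws put $k_f$ on a sphere or a hyperplane, so $(k_f,k_{f'})$ has $O(Z)$ values. The double bond then has $O(\theta Z)$ values by Lemma \ref{count}(2). This gains $\theta$ in $N_I$.

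It remains to treat a closed rung that does not divide $I$ from $O$. At a splitting atom with earlier momentum $k_0$, the later momenta are $k_0+x$, $k_0+y$ and $k_0+x+y$. These pairs $(x,y)$, together with the momenta on $I$, freely parametrize the solutions of momentum conservation. So $k_e-k_{e'}$ is an integer linear form in them.

Suppose this form depends on some pair $(x,y)$. At the last atom where this happens, closing the rung imposes $cx+c'y=b$, with $(c,c')\neq0$ and $b$ already fixed. Together with $x\cdot y=0$ and $x,y\neq0$, this leaves $O(Z)$ choices instead of $O(Z^2)$. We gain in $N_I$.

Now delete $v_1$ and $v_2$. Following the order, each of $e,e'$ is connected to a leg in $I$, and each of $f,f'$ to a leg in $O$. Since the rung does not divide, one of three things happens.
\begin{itemize}
\item One of $e,e'$ is connected to one of $f,f'$. Then $G$ has a cycle through exactly one of $e,e'$.
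\item The first case fails, and one of $e,e'$ is connected to a leg in $O$. Then $G$ has a path between two legs in $O$ through exactly one of $e,e'$.
\item The first case fails, and one of $f,f'$ is connected to a leg in $I$.
\end{itemize}
In the first two cases, sending momentum along the cycle or path changes $k_e-k_{e'}$ and fixes the momenta on $I$. So the form depends on some pair $(x,y)$, and we gain in $N_I$. The third case is the second with the order reversed, and we gain in $N_O$.
\end{proof}

Two atoms joined by a triple bond have equal momenta on their two other edges. Summing over the triple bond replaces them by a single edge with a weight that is bounded, by Lemma \ref{count}(1). We call this \emph{contracting} the triple bond. Bounded weights on edges do not affect Theorem \ref{rigid}. A molecule with two legs and at least one atom is not a tree and has no dividing rung. So if it has no triple bond, its tensor is $O(\theta^{1/2})$.

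\section{Estimates for the ansatz}\label{secans}
Each term of $A$ is a tree with bounded weights on its edges, integrated over a bounded set of times. By Wick's theorem \cite{Jan}, a product of such terms is a sum of Wick ordered terms, in which leaves of different trees are \emph{glued} in pairs to form bonds. There are $C_h$ terms in all. We call an operator \emph{negligible} if its norm $\|\cdot\|_{\Fk}$ is at most $L^{o(1)}\theta^{1/2}$. By (F2), Theorem \ref{rigid}(2) produces negligible operators.

Consider a triple bond between atoms of two different trees. It uses the three child edges of both atoms, and contracting it glues their parent edges. By induction, two subtrees contract to a single edge exactly when they are glued by an isomorphism that respects conjugation.

\subsection{Proof of Proposition \ref{pcov}}
Let $d(t)$ be the supremum of $\langle\xi\rangle^{3d}|\Cs^h-\Cs|$ over times in $[0,t]^2$. The bounds of Appendix \ref{appcount} give $d(t)\leq Ch+C\int_0^t(d+d^3)$. For small $h$, Gronwall's inequality yields $d\leq Ch$.

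The covariance of $A$ is a sum over complete gluings of two trees. Contract all triple bonds. If an atom remains, the term is $O(\theta^{1/2})$. The other terms come from isomorphisms, and at each atom there are two ways to match the children. Their sum therefore satisfies the recursion that defines $\Cs^h$, with $\int\dd\nu$ replaced by $Z^{-2}$ times the sum over large gaps. Lemma \ref{count} and induction on the depth finish the proof. \qed

\subsection{Creation operators}
For a polynomial $P$, let $P^+$ be its pure creation part and let $P^-=(P^+)^*$. Put $\sigma(P)=\sup_k\|P_k\|_2$. The next lemma is the step at which the variance, rather than the Lipschitz constant, enters.

\begin{lem}\label{create}
Let each of $P,P'$ be of the form $\one_QA(s)$ or its conjugate. Let
\[\Ms=\sum J^{\LG}_{klmn}\,|k\rangle\langle l|\,P_m^+P_n'^+,\]
where $k$ and $l$ lie in given cubes, and the four slots of $J^{\LG}$ are assigned in any order. Then $\|\Ms\|_{\Fk}\leq C\sigma(P)\sigma(P')+o(1)$.
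\end{lem}
\begin{proof}
Put $\Ms^*\Ms$ in normal order. Each term is a molecule made of a creation tree and an annihilation tree. The root $v_+$ of the first has the input leg $l'$, a bond $k$, and edges $m',n'$ leading to $P,P'$. The root $v_-$ of the second has the output leg $l$, the same bond $k$, and edges $m,n$. Some leaves of the first tree are glued to leaves of the second. The set $I$ consists of $l'$ and the free leaves of the annihilation tree. The set $O$ consists of $l$ and the free leaves of the creation tree.

Contract all triple bonds other than one between $v_+$ and $v_-$. The result is not a tree with a separating edge. Indeed, any gluing creates a cycle, and without gluings none of $l',k,l$ separates $I$ from $O$.

A dividing rung must meet the path $l',k,l$, so it contains $v_+$ or $v_-$. Suppose it contains $v_+$ but not $v_-$. Then its double bond uses $m'$ and $n'$, so $O=\{l\}$, contrary to parity. The opposite case is excluded in the same way. So the only possible dividing rung is $(v_+,v_-)$. By Theorem \ref{rigid}, all terms are negligible except those of two kinds.

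\emph{Case 1: a triple bond between $v_+$ and $v_-$.} Both pairs of subtrees are glued by isomorphisms. As in the proof of Proposition \ref{pcov}, the sum over isomorphisms is the covariance up to $o(1)$. These terms form a diagonal operator, bounded by $C\sigma(P)^2\sigma(P')^2+o(1)$ because of Lemma \ref{count}(1).

\emph{Case 2: a closed dividing rung $(v_+,v_-)$.} One subtree of $v_+$ is glued to one subtree of $v_-$ by an isomorphism. The other two subtrees $P_1,P_2\in\{P,P'\}$ are not glued, and closing the rung gives them root momenta $l$ and $l'$. We obtain at most four operators
\[\sum_{l,l'}c(l,l')\,|l\rangle\langle l'|\,P_{1,l}^+P_{2,l'}^-,\qquad|c|\leq\big(\sigma(P_1^c)\sigma(P_2^c)+o(1)\big)W.\]
Here $P_j^c$ is the other member of $\{P,P'\}$, and $W(l,l')$ is $Z^{-2}$ times the number of decorations of the double bond. By Lemma \ref{count},
\begin{equation}\label{W}
W\leq C\theta/Z,\qquad\sum_{l'}W(l,l')+\sum_lW(l,l')\leq C.
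\end{equation}
Exchange $P_{1,l}^+$ and $P_{2,l'}^-$. The commutator consists of molecules in which these two subtrees are glued as well. These are negligible, unless they belong to Case 1. In Case 1 they vanish, since two edges at $v_+$ would have the same momentum.

After the exchange, the Cauchy--Schwarz inequality bounds the matrix element between $\Psi$ and $\Psi'$ by $\sup(|c|/W)$ times
\[\Big(\sum_{l,l'}W\|P_{2,l'}^+\Psi_l\|^2\Big)^{1/2}\Big(\sum_{l,l'}W\|P_{1,l}^+\Psi'_{l'}\|^2\Big)^{1/2}.\]
So it suffices to show, for each $l$, that
\[\Big\|\sum_{l'}W(l,l')P_{l'}^-P_{l'}^+\Big\|_{\Fk}\leq C\sigma(P)^2+o(1),\]
and likewise with $l$ and $l'$ exchanged.

Put this operator in normal order. Its constant term is at most $C\sigma(P)^2$. The term without gluings has norm at most $L^{o(1)}\max W$. Every other term is a connected molecule with two root legs and at least one free leaf. Place both root legs in $I$ if there is a free creation leaf, and in $O$ otherwise. Theorem \ref{rigid}(1) then bounds the term by $L^{o(1)}\|W(l,\cdot)\|_{\ell^2}\leq L^{o(1)}Z^{-1/2}$.
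\end{proof}

\subsection{Proof of Proposition \ref{plip}}
Differentiating \eqref{ansatz} selects a leaf, and hence a path from that leaf to the root. Thus $DA(t)$ is a sum over $n\leq\tau/h$ of $3^n$ integrals, over subsets of $\{t>s_1>\dots>s_n>0\}$, of Wick products
\[:\!\Rs\,M_1\,\Rs\,M_2\cdots M_n\,\Rs\sqrt{n_h}\!:.\]
Up to conjugation and a factor $\pm i$, each $M_j$ is $J^{\LG}(A,A,\cdot)$ at time $s_j-h$, with some position of the free slot.

Split each Gaussian in this product into its creation and annihilation parts. Every term is a tree, with the selected leaf in $I$ and the root in $O$. By Theorem \ref{rigid} it is negligible unless one edge separates $I$ from $O$. Such an edge lies on the selected path. Up to negligible terms, the Wick product is therefore a sum of $n+1$ ordinary operator products. In each of them, the first few $M_j$ are replaced by their pure creation parts and the remaining ones by their pure annihilation parts.

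Decompose all inputs into cubes. Each factor is then an operator covered by Lemma \ref{create}, or the adjoint of one. Proposition \ref{pcov} gives $\sum_Q\sigma(\one_QA(s))\leq C+o(1)$. At each step the output lies in at most $C$ cubes. By (F1),
\[|A(t)|_{\Lip}\leq C\sum_{n\geq0}(n+1)\frac{(C\tau)^n}{n!}+o(1)\leq C+o(1).\]
The same expansion with $s_1$ fixed bounds $\eta$, and \eqref{eqA} then bounds $\partial_tA$. \qed

\subsection{Proof of Proposition \ref{pres}}
Expand $-iJ^{\LG}(A,A,A)(t)$ by Wick's theorem. Each term consists of a root atom $v$ with three subtrees, and gluings between different subtrees. The term without gluings is $\eta(t+h)$.

In the other terms, contract all triple bonds. A triple bond at $v$ must join $v$ to the root $v'$ of one subtree. It occurs exactly when the other two subtrees of $v$ are glued by isomorphisms to two subtrees of $v'$. The third subtree of $v'$ is then free, and it contributes $A_k(s-h)$, where $s$ is the time of $v'$.

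If $v'$ is in the first or the third slot of $v$, there are two matchings, and the factor is $(-i)^2$. If $v'$ is in the second slot, there are two matchings, and the factor is $(-i)\cdot i$. The total coefficient is therefore a lattice sum of $2\Cs^h_1\Rs_2\Cs^h_3-4\Rs_1\Cs^h_2\Cs^h_3$, up to $o(1)$. By Lemma \ref{count} it equals $\Sigma^h(t,s,k/L)+o(1)$. The $o(1)$ error goes into $E_1$, by Proposition \ref{plip}.

Every remaining molecule has a cycle and no triple bond. Put into $E_2$ the decorations that close a rung which is dividing for some splitting of the legs. Put the other decorations into $E_1$. Each flattening of the kernel of $DE_1$ that occurs in (F2) has the root in $O$ and the differentiated leaf in $I$. So Theorem \ref{rigid}(2) and (F1) give $|E_1|_{\Lip}=o(1)$.

For $E_2$, cut the molecule on both sides of the closed rung. The kernel is then dominated by a composition $T''WT'$. Here $W$ is the kernel of the closed rung, and $T',T''$ are the tensors of the two sides. These are bounded by Theorem \ref{rigid}(1), applied to each component. By \eqref{W}, with constants now depending on $h$,
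\[\|T''WT'\|_{\mathrm{HS}}^2\lesssim\|W\|_{\mathrm{HS}}^2\lesssim(\theta/Z)L^d=\theta L.\]
Hypercontractivity gives $\|E_2\|_q\leq L^{o(1)}(\theta L)^{1/2}\leq L^{1/2-1/(30d)}$. \qed

\section{Small gap atoms and the spaces $\Xc_n$}\label{secnorm}
\subsection{Gaussian comparison}
Let $g'$ be an independent copy of $g$. Let $w,w'$ denote further independent standard Gaussian vectors. We use three standard inequalities, for $2\leq p\leq q$.
\begin{enumerate}[(G1)]
\item For a polynomial $\Phi$ with values in a normed space, $\|\Phi-\Eb\Phi\|_p\leq\frac\pi2\|D\Phi(g)g'\|_p$. This is \cite[Theorem 2.2]{Pis}.
\item For deterministic real-linear maps $T$ and $\Lambda$, we have $\|\Lambda Tg'\|_p\leq\|T\|\,\|\Lambda w\|_p$. This follows from Jensen's inequality, since $\|T\|w$ has the law of $Tg'$ plus an independent Gaussian.
\item For independent symmetric random matrices of size $L^{O(1)}$, we have $\|\sum Y_r\|_p\leq C\sqrt q\,(\sum\|Y_r\|_p^2)^{1/2}$. This follows from the noncommutative Khintchine inequality; see \cite{BLNV}.
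\end{enumerate}

Let $J$ be a tensor supported on $k_1-k_2+k_3=k$. Restrict it to four cubes, and consider two quantities. The first is $\|J(w,w',\cdot)\|_q$, for any position of the free slot. The second is the sum of the absolute values of the entries with two given indices. Let $\beta(J)$ be the supremum of both quantities over all these choices.

Split $J^\omega$ according to whether both gaps are large. By Schur's test and Lemma \ref{count}, each part satisfies the hypotheses of Lemma \ref{matrix} after division by a constant. Hence
\begin{equation}\label{beta}
\beta(J^\omega)\leq C\qquad\text{uniformly in }\omega.
\end{equation}
By (F1) and (F2), we also have $\beta(J^*)=o(1)$.

\subsection{Cutting a small gap atom}
Let $\Sc$ be the set of small gaps with $|r|\leq C_hL$, where $C_h$ is large enough to include all differences of points in the support of $A$. Then $|\Sc|\leq C_hL^{11/10}$. For $r\in\Sc$ and $c\in\Zb$, define
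\[\zeta_{r,c}(s)=Z^{-1}\sum_{m\cdot r=c}A_m(s)\overline{A_{m+r}(s)},\qquad(\Xi(s)f)_k=\sum_{r\in\Sc}\zeta_{r,k\cdot r}(s)f_{k+r}.\]
By inclusion--exclusion on the two gaps,
\begin{equation}\label{cut}
J^{\SG}(A,A,A)=2\,\Xi A-J'(A,A,A),
\end{equation}
where $J'$ has entries $O(1/Z)$ and both of its gaps lie in $\Sc\cup\{0\}$. All flattenings of $J'$ have norm $O(|\Sc|/Z)$, so $\beta(J')=o(1)$.

An \emph{elementary operator} is a map $(Sf)_k=\lambda_kf_{k+r}$, with $r\in\Sc$ and deterministic $|\lambda_k|\leq1$.

\begin{lem}\label{slot}
Let $\Psi$ be a real-linear map from operators to matrices, which may depend on $g$ and on other variables independent of $g'$. If $2\leq p\leq p'\leq q$ and $1/p\geq1/p'+2/q$, then
\[\|\Psi(D\Xi\,g')\|_p\leq\varepsilon^2\sup_{S\ \mathrm{elementary}}\|\Psi(S)\|_{p'}.\]
In particular, $\|\Xi\|_{q/3}\leq C\varepsilon^2$.
\end{lem}
\begin{proof}
We first bound $D\zeta$. For $f$ supported in $|k|\leq C_hL$, consider the matrix
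\[T(f):v\mapsto\Big(Z^{-1/2}\sum_{m\cdot r=c}v_m\overline{f_{m+r}}\Big)_{r,c}.\]
The two flattenings that enter (F2) for $T(w)$ have norms $O(1)$ and $(|\Sc|/Z)^{1/2}$. So $\|T(w)\|_q\leq L^{o(1)}$. By (G1), (G2) and Proposition \ref{plip}, also $\|T(A)\|_q\leq L^{o(1)}$. Now $D\zeta$ is $Z^{-1/2}T(A)DA$ plus a similar term. Hence $\|D\zeta\|_{q/2}\leq L^{o(1)}Z^{-1/2}$.

Apply (G2) conditionally, and then H\"older's inequality. This replaces $D\zeta\,g'$ by independent Gaussians $w_{r,c}$, at the cost of $\|D\zeta\|_{q/2}$. For fixed $r$, the resulting operator is $\max_c|w_{r,c}|$ times an elementary one, and this maximum has $L^q$ norm $L^{o(1)}$. Summing over $r$ by (G3) gives the total factor
\[L^{o(1)}(|\Sc|/Z)^{1/2}\leq L^{-9/20+o(1)}\leq\varepsilon^2.\]
The last statement follows from (G1), because $\Eb\,\Xi=0$ by covariance.
\end{proof}

\subsection{Definition of the norm}
An \emph{input} is a covariant polynomial $F$, or $\Xi(s)F$ for such an $F$. An \emph{expression} is formed from inputs by repeatedly applying tensors supported on $k_1-k_2+k_3=k$. A \emph{version} of an expression is obtained by replacing some of its operators $\Xi(s)$ by elementary operators.

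For a version $F$, let $\#F$ be the number of replacements. Let $\deg F$ be the sum of the degrees of its covariant polynomials, plus $3\deg A$ for each remaining $\Xi$. Let $\partial F$ be the Jacobian of $F$ computed with the remaining $\Xi$'s \emph{frozen}. For an expression $E$, put
\[K_Q(E)=\sup_{F\text{ version of }E}\varepsilon^{\#F}\,\|\one_Q\partial F\|_{q/\deg F}.\]
Let $\Xc_n$ be the span of the expressions of degree at most $n$, with
\[|F|=\inf\Big\{\sum_j\sum_QK_Q(E_j):F=\sum_jE_j\Big\}.\]

Every version is covariant up to a fixed shift $r$: the substitution of Section \ref{secnot} multiplies $F_k$ by $e^{i(\phi+(k+r)\cdot z)}$. So a version has mean zero. For two versions, $\Eb F_kF'_{k'}=0$, and $\Eb F_k\overline{F'_{k'}}$ vanishes unless $k-k'$ has one particular value.

\begin{lem}\label{compare}
Let $F,F_1,F_2$ be versions of expressions $E,E_1,E_2$ of degree at most $(\log L)^3$.
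\begin{enumerate}[(1)]
\item Let $\Lambda$ be a real-linear map from $\ell^2(Q)$ to matrices, possibly random but independent of $g$. For $2\leq p\leq q/\deg F$,
\[\varepsilon^{\#F}\|\Lambda\one_QF\|_p\leq CK_Q(E)\big(\|\Lambda w\|_p+\varepsilon^{1/2}\|\Lambda w\|_q\big).\]
\item Let $B(f,f')=\one_{Q_0}J(\one_{Q_1}f,\one_{Q_2}f',\one_{Q_3}\cdot)$, with any position of the free slot. Then
\[\varepsilon^{\#F_1+\#F_2}\|B(F_1,F_2)\|_{q/(\deg F_1+\deg F_2)}\leq C\beta(J)K_{Q_1}(E_1)K_{Q_2}(E_2).\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\mathfrak m$ be the supremum of $\varepsilon^{\#F}\|\Lambda\one_QF\|_{q/\deg F}$ over all versions. It is finite. Apply (G1). The derivative $DF\,g'$ is $\partial F\,g'$ plus at most $(\log L)^3$ terms in which one $\Xi$ is replaced by $D\Xi\,g'$.

The first term is estimated by (G2). By Lemma \ref{slot}, each of the others is at most $\varepsilon^2$ times the supremum over versions with one more replacement. The exponents match, because a replacement lowers the degree by at least $3$. Thus
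\[\varepsilon^{\#F}\|\Lambda\one_QF\|_p\leq CK_Q(E)\|\Lambda w\|_p+C(\log L)^3\varepsilon\,\mathfrak m.\]
Taking $p=q/\deg F$ gives $\mathfrak m\leq CK_Q(E)\|\Lambda w\|_q$. Inserting this bound proves (1).

(2) The mean of $B(F_1,F_2)$ is zero or a weighted shift. Its weights are at most $\beta(J)\sup_{Q_1}\|F_{1,k}\|_2\sup_{Q_2}\|F_{2,k}\|_2$. This has the required size, by (1) with $p=2$ and $\Lambda$ a coordinate.

Apply (G1) to the fluctuation. By (G2), used conditionally on $g$, and H\"older's inequality,
\[\|B(\partial F_1g',F_2)\|_{q/(\deg F_1+\deg F_2)}\leq\|\one_{Q_1}\partial F_1\|_{q/\deg F_1}\|B(w,F_2)\|_{q/\deg F_2}.\]
By (1) with $\Lambda=B(w,\cdot)$, the last factor is at most $C\varepsilon^{-\#F_2}K_{Q_2}(E_2)\beta(J)$. The term containing $\partial F_2$ is symmetric. The terms in which a $\Xi$ is differentiated are absorbed by Lemma \ref{slot}, exactly as in (1).
\end{proof}

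\subsection{Proof of Proposition \ref{pnorm}}
Part (a) holds by definition.

The frozen Jacobian of $J(F_1,F_2,F_3)$ is a sum of three terms of the form $B(F_1,F_2)\partial F_3$. So Lemma \ref{compare}(2) and H\"older's inequality show that $J$ has norm at most $C\beta(J)$. Together with \eqref{beta}, this proves (b).

The versions of $\Xi A$ are $\Xi A$ itself and the vectors $SA$. By Lemma \ref{slot}, $|\Xi A|\leq C_h\varepsilon|A|_{\Lip}$. Hence \eqref{cut} gives (c).

For (e), apply Lemma \ref{compare}(1) twice. First take $\Lambda f=f$ and $p=2$. Then take for $\Lambda f$ the diagonal matrix of the values of $\sum f_ke^{i(k\cdot z-|k|^2t)}$ on a net of $L^{O(1)}$ points. In the second case $\|\Lambda w\|_q\leq C\sqrt q\,L^{d/2}$. Part (e) also shows that $|\cdot|$ is a norm.

For (d), we claim that the tensors $J^\omega$ restricted to four cubes take only $L^{O(1)}$ forms, up to translating the cubes. Let $z_j$ be the position of $k_j$ in its cube. Momentum conservation and the conditions $x,y\neq0$ take $O(1)$ forms. The condition $x\cdot y=\omega$ reads
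\[\ell(z_1,z_2,z_3)=-(z_1-z_2)\cdot(z_3-z_2),\]
where $\ell$ is an integer affine function. Only the set of points with $|\ell|\leq dL^2$ matters. This set, and the values of $\ell$ on it, are determined by an affine basis of the set and the values of $\ell$ there. This proves the claim. Since $p\geq\log L$, the supremum in (d) costs only a constant, and (d) follows from Lemma \ref{compare}(2). \qed

\section{Linearization and the end of the proof}\label{secend}
\subsection{Time dependent norms}
For a Banach space $E$ and $\kappa\geq0$, let $X_\kappa(E)$ consist of the functions
\[F(t)=\sum_{m\in\Zb}\int_{[0,\tau]}c_{m,s}(t)\dd F_m(s),\qquad c_{m,s}(t)=e^{i\mu mt}\one_{t\geq s},\]
where the $F_m$ are $E$-valued measures. The norm $\|F\|_{X_\kappa}$ is the infimum of $\sum_m\int e^{-\kappa s}|\mathrm dF_m|$. Note that $\|F\|_{X_0}\leq|F(0)|+\int_0^\tau|\partial_tF|$ and $\|F\|_{X_0}\leq e^{\kappa\tau}\|F\|_{X_\kappa}$.

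Products and conjugates of the functions $c_{m,s}$ have the same form, and a product takes the larger value of $s$. For $m\neq0$, the primitive of $c_{m,s}$ is $(c_{m,s}-e^{i\mu ms}c_{0,s})/(i\mu m)$. The primitive of $c_{0,s}$ is $\int_s^\tau c_{0,r}\dd r$. Hence, for any family of $L^{O(1)}$ real-trilinear maps $T_\omega$ that are complex linear or conjugate linear in each slot and have norm at most $1$,
\begin{equation}\label{duh}
\Big\|\sum_\omega\int_0^te^{i\mu\omega s}T_\omega(F_1,F_2,F_3)\dd s\Big\|_{X_\kappa}\leq C\Big(\frac1\kappa+\frac{\log L}\mu\Big)\|F_1\|_{X_0}\|F_2\|_{X_0}\|F_3\|_{X_\kappa}.
\end{equation}
The weighted norm may be placed on any of the three factors. If the $F_j$ have only $m=0$ components and $\omega=0$ is omitted, then the term $1/\kappa$ is absent, and we may take $\kappa=0$.

Write \eqref{eqa} as $a=a_{\mathrm{in}}+\Ic(a)$. For inputs in $\Xc_n$, or in given cubes, only $L^{O(1)}$ values of $\omega$ contribute to $\Ic$. So \eqref{duh} applies. We omit the index of $\Xc_n$, because all degrees below are at most $C_hN\leq(\log L)^3$.

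\subsection{Proof of Theorem \ref{main}}
\emph{Step 1: the error of the ansatz.} By Proposition \ref{plip}, we have $\|A\|_{X_0(\Xc)}\leq K$ with $K$ independent of $h$. We claim that
\begin{equation}\label{rho}
a_{\mathrm{in}}+\Ic(A)-A=\rho_1+\rho_2,\qquad\|\rho_1\|_{X_0(\Xc)}\leq Ch+o(1),
\end{equation}
where
\[\rho_2(t)=\one_{|k|>L^2}\,a_{\mathrm{in}}+\int_h^tE_2(s-h)\dd s.\]

The remaining difference of the initial data is $O(h)$ in $\Xc$, by the decay of $\nin$. The terms with $\omega\neq0$ contribute $O(\log L/\mu)$, and $J^*$ contributes $o(1)$. The interval $[0,h]$ contributes $O(h)$.

For $t\geq h$, Propositions \ref{plip} and \ref{pnorm}(b) allow us to replace $J^0(A,A,A)(t)$ by its value at $t-h$, with error $O(h)$. Propositions \ref{pres} and \ref{pnorm}(c) then give
\[-iJ^0(A,A,A)(t)=\eta(t)+\int_h^{t-h}\Sigma^h(t-h,s)A(s-h)\dd s+E_2(t-h)+O(h)+o(1),\]
with errors measured in $\Xc$. We have $|\Sigma^h(t-h,s)-\Sigma(t,s)|\leq Ch$ and $|A(s-h)-A(s)|\leq Ch$. Comparing with \eqref{eqA} proves \eqref{rho}.

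\emph{Step 2: a polynomial corrector.} Fix $\kappa$ large in terms of $K$, independently of $h$. By \eqref{duh} and Proposition \ref{pnorm}(b), the linear part of the map $b\mapsto\Ic(A+b)-\Ic(A)$ has norm at most $1/4$ on $X_\kappa(\Xc)$. Its quadratic and cubic parts have norm at most some $C_\kappa$.

Solve $b=\rho_1+z\big(\Ic(A+b)-\Ic(A)\big)$ as a formal series $b=\sum_jz^jb_j$. The norms of the coefficients are dominated by those of the solution of
\[y=y_0+z\big(y/4+C_\kappa(y^2+y^3)\big),\qquad y_0=\|\rho_1\|_{X_\kappa(\Xc)}.\]
For $h$ small and $L$ large, this majorant converges at $z=2$ and is at most $4y_0$ there. Thus $\|b_j\|_{X_\kappa(\Xc)}\leq4y_02^{-j}$ for $j\leq3N+1$. Put $B=A+\sum_{j\leq N}b_j$. Then
\begin{equation}\label{AB}
\|B-A\|_{X_0(\Xc)}\leq Ch+o(1)\leq1,\qquad B=a_{\mathrm{in}}+\Ic(B)-\rho_2-\rho_3.
\end{equation}
Here $\rho_3$ collects the terms of order greater than $N$, and $\|\rho_3\|_{X_0(\Xc)}\leq C2^{-N}$.

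\emph{Step 3: the remainder.} Let $\|f\|_Y=\sum_Q\|\one_Qf\|_{\ell^2}$. For each realization in a good event, we solve for $f=a-B$ in $X_\kappa(Y)$. The equation is
\begin{equation}\label{eqf}
f=\rho_2+\rho_3+\Ic(B+f)-\Ic(B).
\end{equation}
Integrate the bounds of Propositions \ref{pres} and \ref{pnorm}(d),(e) against the measures that represent $B$, $\rho_2$ and $\rho_3$. Then apply Markov's inequality with exponent $p=(\log L)^2$ and threshold $e^2$ times the $L^p$ bound. We obtain an event $\mathcal E$, of probability at least $1-e^{-(\log L)^2}$, on which these integrated bounds hold pathwise, up to a constant.

On $\mathcal E$ we have $\|\rho_2+\rho_3\|_{X_\kappa(Y)}\leq C_hL^{1/2-1/(30d)}$. By (d) and \eqref{duh}, applied cube by cube, the linear part of \eqref{eqf} has norm at most $C(K+1)^2(\kappa^{-1}+\log L/\mu)$. This is at most $1/4$ if $\kappa$ was chosen large enough.

For the nonlinear parts we use the Strichartz estimate of Bourgain and Demeter \cite{BD}. If $f$ is supported in a cube and $u_f(t,z)=\sum f_ke^{i(k\cdot z-|k|^2t)}$, then
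\[\|u_f\|_{L^r([0,2\pi]^{d+1})}\leq L^{o(1)}\big(1+L^{d/2-(d+2)/r}\big)\|f\|_{\ell^2}.\]
The pairing of $J^\omega(f_1,f_2,f_3)$ with $f_0$ is $Z^{-1}$ times a Fourier coefficient in $t$ of the spatial mean of $u_{f_1}\overline{u_{f_2}}u_{f_3}\overline{u_{f_0}}$. The only exception is $\omega=0$, where one subtracts the terms with a zero gap. Those terms, like $J^*$, are bounded by $CZ^{-1}\prod\|f_j\|_{\ell^2}$.

For the quadratic terms, put $B$ in $L^\infty$ using (e), and the other three factors in $L^3$. For the cubic term, put all four factors in $L^4$. The resulting multilinear norms are at most
\[Z^{-1}L^{d/2+o(1)}\big(1+L^{(d-4)/2}\big)\leq L^{-1/2+o(1)}\qquad\text{and}\qquad Z^{-1}L^{d-2+o(1)}=L^{-1+o(1)}.\]
Therefore \eqref{eqf} is a contraction on the ball of radius $L^{1/2-1/(40d)}$ in $X_\kappa(Y)$.

Since $Y\subset\ell^1$, the function $a=B+f$ gives a solution of \eqref{nls} in the Wiener algebra on $[0,\tau T_{\mathrm{res}}]$. Solutions in that class are unique and keep the smoothness of their data.

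\emph{Step 4: the limit.} On $\mathcal E$ we have $\sup_t\|f\|_{\ell^2}^2\leq L=o(L^d)$. Off $\mathcal E$ we have $\|a(t)\|_{\ell^2}\leq\|a_{\mathrm{in}}\|_{\ell^2}$, by conservation of mass. So \eqref{AB} and Proposition \ref{pnorm}(e) give
\[\sup_{t\leq\tau}L^{-d}\,\Eb\|a(t)-A(t)\|_{\ell^2}^2\leq Ch^2+o(1).\]
By the Cauchy--Schwarz inequality and Proposition \ref{pcov}, the quantity in \eqref{lim1} has upper limit at most $Ch$. Letting $h\to0$ proves \eqref{lim1}.

By the Gaussian Poincar\'e inequality and Proposition \ref{plip}, the variance of $L^{-d}\sum_k\varphi(k/L)A_k(t)\overline{A_k(s)}$ is $O(L^{-d})$. The same comparison with $A$ then proves \eqref{lim2}. \qed

\appendix
\section{Auxiliary results}
\subsection{Counting estimates}\label{appcount}
\begin{proof}[Proof of Lemma \ref{count}]
We count lattice points in an arbitrary box of side $CL$. If $e$ is primitive, a hyperplane normal to $e$ contains at most
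\begin{equation}\label{plane}
C\big(L^{d-1}/|e|+L^{d-2}\big)
\end{equation}
such points. Indeed, if their differences span a space of dimension less than $d-1$, the second term suffices. Otherwise the lattice $e^\perp\cap\Zb^d$, which has covolume $|e|$, has a fundamental domain of diameter $O(L)$. Then the first term suffices.

A sphere contains at most $CL^{d-4/3}$ such points. To see this, fix $d-2$ coordinates and use Jarn\'ik's bound $O(L^{2/3})$ for lattice points on a strictly convex curve \cite{Jar}.

If two adjacent entries of a quadruple are given, a third entry lies on a hyperplane normal to their gap. If two opposite entries are given, a third lies on a sphere. This proves (2) and the second half of (1).

If one entry is given, we count the pairs $(x,y)$ in two boxes with $x\cdot y=\omega$. For fixed $x$, any two solutions $y$ differ by a vector $y'\perp x$ with $|y'|\leq CL$. So by \eqref{plane}, the count is at most
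\[CL^d+C\sum_{\substack{e\text{ primitive}\\|e|\leq CL}}\frac L{|e|}\Big(\frac{L^{d-1}}{|e|}+L^{d-2}\Big)\leq CZ^2,\]
since $d\geq3$. A box contains at most $CL\theta^{-d}=CL^{11/10}$ small gaps, and each leaves $CZ$ choices for the other gap. This proves (3).

For smooth $F$ with compact support, we have $Z^{-2}\sum_{x\cdot y=0}F(x/L,y/L)\to\int F\dd\nu$. This is Heath-Brown's theorem \cite{HB}, in the form given in \cite{DKMV2}; see also \cite[Theorem B]{DKMV}. The singular series is $\sum_{m\geq1}\phi(m)m^{-d}=\zeta(d-1)/\zeta(d)$, where $\phi$ is Euler's function. By (1), the limit extends to continuous $F$, uniformly on compact families. By (3), the small gaps can be dropped. So can the $O(L^d)$ terms with a zero gap.
\end{proof}

The lemma also gives $\nu(U\times U')\leq C$ for all unit cubes $U,U'$. For fixed $\xi$, confining two of $\xi_1,\xi_2,\xi_3$ to unit cubes confines $x$ and $y$ to bounded boxes. Moreover $\max_j|\xi_j|\geq|\xi|/3$. Hence, with $\|\Cs\|=\sup\langle\xi\rangle^{3d}|\Cs|$,
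\[\|\Gamma\|\leq C\|\Cs\|^3,\qquad\sup|\Sigma|\leq C\|\Cs\|^2\sup|\Rs|,\]
and the same bounds hold for the trilinear forms. So \eqref{dia} is locally solvable by contraction, and solutions are unique by Gronwall's inequality. A solution is Lipschitz in both time variables in these norms.

\subsection{A random matrix bound without logarithms}
\begin{lem}\label{matrix}
Let $J$ be a real tensor with four indices, each taking $L^{O(1)}$ values, and suppose all its flattenings have norm at most $1$. Suppose also that either all $2\to2$ flattenings, or all $1\to3$ flattenings, have norm at most $\theta$. Then $Y=\big(\sum_{m,n}J_{klmn}w_mw'_n\big)_{k,l}$ satisfies $\|Y\|_q\leq C$.
\end{lem}
\begin{proof}
By taking real and imaginary parts, we may assume that $w,w'$ are real. Split each into creation and annihilation parts, so that $Y=Y^{++}+Y^{+-}+Y^{-+}+Y^{--}$. By (F1) and symmetry, it suffices to bound $\|Y^{++}\|_{\Fk}$ and $\|Y^{+-}\|_{\Fk}$.

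We use the following observation. Suppose copies of $J$ are joined by bonds, and the bonds are oriented without cycles. Then the resulting operator is a composition of flattenings, so its norm is at most the product of their norms. We are free to choose the orientation.

Suppose first that the $2\to2$ flattenings are small. Then $\|Y^{+-}\|_{\Fk}=o(1)$ by (F2). Normal ordering $(Y^{++})^*Y^{++}$ gives four terms. The fully contracted term has norm at most $1$. The uncontracted term consists of two copies of $J$ joined by one bond, of types $1\to3$ and $3\to1$. Reversing the bond makes both of type $2\to2$, so this term is $o(1)$.

Each of the other two terms has the form $\sum_jR_j$. Here $j$ runs over the at most $2q^2$ quanta of one Gaussian. The operator $R_j$ is a fixed self-adjoint operator of norm at most $1$, acting on the matrix index and the $j$-th quantum. It consists of two copies of $J$ joined by a double bond.

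For $i\neq j$, the product $R_iR_j$ is a chain $v_1,v_2,v_3,v_4$ with a double, a single and a double bond. The atoms $v_1$ and $v_4$ each have one free input and one free output. The atom $v_2$ has one free input, and $v_3$ has one free output. Orient all bonds from $v_4$ towards $v_1$. Then $v_2$ and $v_3$ are of type $2\to2$, so $\|R_iR_j\|\leq\theta^2$. The Cotlar--Stein lemma gives $\|\sum_jR_j\|\leq1+2q^2\theta\leq2$.

Suppose now that the $1\to3$ flattenings are small. Then $\|Y^{++}\|_{\Fk}=o(1)$. Normal ordering $(Y^{+-})^*Y^{+-}$ gives two terms. The uncontracted one consists of two copies of type $2\to2$ joined by one bond. Reversing that bond gives types $1\to3$ and $3\to1$, so this term is $o(1)$. The contracted one is again a sum $\sum_jR_j$ with $\|R_j\|\leq1$. In $R_iR_j$ all four copies are of type $2\to2$, and reversing the single bond gives $\|R_iR_j\|\leq\theta^2$. We conclude as before.
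\end{proof}

\begin{thebibliography}{99}
\bibitem{BLNV} A. S. Bandeira, K. Lucca, P. Nizi\'c-Nikolac and R. van Handel. Matrix chaos inequalities and chaos of combinatorial type. arXiv:2412.18468.
\bibitem{BLM} M. Bayati, M. Lelarge and A. Montanari. Universality in polytope phase transitions and message passing algorithms. \emph{Ann. Appl. Probab.} 25 (2015).
\bibitem{BD} J. Bourgain and C. Demeter. The proof of the $\ell^2$ decoupling conjecture. \emph{Ann. of Math.} 182 (2015).
\bibitem{Boz} M. Bo\.zejko. Ultracontractivity and strong Sobolev inequality for $q$-Ornstein--Uhlenbeck semigroup $(-1<q<1)$. \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 2 (1999).
\bibitem{BGHS} T. Buckmaster, P. Germain, Z. Hani and J. Shatah. Effective dynamics of the nonlinear Schr\"odinger equation on large domains. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{DELRV} S. Dartois, O. Evnin, L. Lionni, V. Rivasseau and G. Valette. Melonic turbulence. \emph{Comm. Math. Phys.} 374 (2020).
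\bibitem{DH21} Y. Deng and Z. Hani. Full derivation of the wave kinetic equation. \emph{Invent. Math.} 233 (2023).
\bibitem{DH23} Y. Deng and Z. Hani. Derivation of the wave kinetic equation: full range of scaling laws. arXiv:2301.07063.
\bibitem{DHlong} Y. Deng and Z. Hani. Long time justification of wave turbulence theory. arXiv:2311.10082.
\bibitem{DNY} Y. Deng, A. R. Nahmod and H. Yue. Random tensors, propagation of randomness, and nonlinear dispersive equations. \emph{Invent. Math.} 228 (2022).
\bibitem{DKMV} A. Dymov, S. Kuksin, A. Maiocchi and S. Vl\u{a}du\c{t}. The large-period limit for equations of discrete turbulence. arXiv:2104.11967.
\bibitem{DKMV2} A. Dymov, S. Kuksin, A. Maiocchi and S. Vl\u{a}du\c{t}. A refinement of Heath-Brown's theorem on quadratic forms. \emph{Sb. Math.} 214 (2023).
\bibitem{FGH} E. Faou, P. Germain and Z. Hani. The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation. \emph{J. Amer. Math. Soc.} 29 (2016).
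\bibitem{HB} D. R. Heath-Brown. A new form of the circle method, and its application to quadratic forms. \emph{J. Reine Angew. Math.} 481 (1996).
\bibitem{HR} X.-Y. Hu and V. Rosenhaus. Random coupling model of turbulence as a classical Sachdev--Ye--Kitaev model. arXiv:2303.03421.
\bibitem{Jan} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem{Jar} V. Jarn\'ik. \"Uber die Gitterpunkte auf konvexen Kurven. \emph{Math. Z.} 24 (1926).
\bibitem{Kra59} R. H. Kraichnan. The structure of isotropic turbulence at very high Reynolds numbers. \emph{J. Fluid Mech.} 5 (1959).
\bibitem{Kra61} R. H. Kraichnan. Dynamics of nonlinear stochastic systems. \emph{J. Math. Phys.} 2 (1961).
\bibitem{LEC} A. Lempel, S. Even and I. Cederbaum. An algorithm for planarity testing of graphs. In \emph{Theory of Graphs (Rome, 1966)}. Gordon and Breach, 1967.
\bibitem{Naz} S. Nazarenko. \emph{Wave Turbulence}. Lecture Notes in Physics 825. Springer, 2011.
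\bibitem{Pis} G. Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Mathematics 1206. Springer, 1986.
\bibitem{Wyld} H. W. Wyld. Formulation of the theory of turbulence in an incompressible fluid. \emph{Ann. Physics} 14 (1961).
\bibitem{Zah} S. Zahedi. Discrete wave turbulence for a coupled system of quintic Schr\"odinger equations. arXiv:2603.02393.
\end{thebibliography}
\end{document}
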